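\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\inv}{^{-1}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ave}[2]{\E_{#1\in\Phi_{#2}}}
\DeclareMathOperator{\osc}{osc}

\title[Ergodic and return times theorems in von Neumann algebras]{Pointwise ergodic and return times theorems for amenable groups acting on von Neumann algebras}
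\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Birkhoff's ergodic theorem has been extended by covering arguments in two quite different directions.
One is Lindenstrauss's theorem \cite{Lin}, according to which the ergodic averages of an amenable group converge almost everywhere along every tempered F\o{}lner sequence.
The other is Bourgain's return times theorem \cite{BFKO}.
It says that the values of a bounded function along a typical orbit of one system can be inserted as weights into the ergodic averages on every other system.

Following earlier work of Ornstein and Weiss \cite{OW}, Zorin-Kranich \cite[Chapter 5]{ZKthesis}, \cite{ZK} joined these two lines and proved the return times theorem for all second countable amenable groups.
His argument rests on two ideas, which are the starting point of this article.
The Vitali lemma in the proof of Bourgain, Furstenberg, Katznelson, and Ornstein is replaced by Lindenstrauss's \emph{random} covering.
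Moreover, as in the work of Lesigne, Mauduit, and Moss\'e \cite{LMM} on $\Z$, the hypothesis is made a property of a single weight, expressed through the correlations of that weight with its own translates.

In a von Neumann algebra there are no points to be covered, and the pointwise theory has developed by other means.
The analog of Birkhoff's theorem is due to Lance \cite{Lance} and Yeadon \cite{Yeadon}, and the $L^p$ theory to Junge and Xu \cite{JX}.
Hong, Liao, and Wang \cite{HLW} treated ball averages under a doubling condition.
Cadilhac and Wang \cite{CW} used quasi-tilings to construct, in every amenable group, \emph{some} F\o{}lner sequence for which the maximal inequality and the pointwise theorem hold.
Chakraborty, Xia, and Zacharias \cite{CXZ} obtained good subsequences of two-sided F\o{}lner sequences in unimodular groups by comparison with a Markov operator.
To our knowledge, Lindenstrauss's theorem itself, for an arbitrary tempered sequence, has remained open in this setting.

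Our first result settles this problem.
We prove the weak type $(1,1)$ maximal inequality and the pointwise ergodic theorem in $L^1$ for every tempered F\o{}lner sequence and every trace-preserving action.
The proof interleaves the random covering with Cuculescu's construction of stopping projections \cite{Cuc}.
The bad set is not fixed in advance: at each scale it is recomputed, as a spectral projection, after the projections selected at larger scales have been removed.

Less is known about weighted averages.
Besicovitch weights were treated by Chilin, Litvinov, and Skalski \cite{CLS}, and a Wiener--Wintner theorem was proved by Litvinov \cite{Lit}.
Bikram, Kundu, and Hariharan \cite{BKH} recently extended the latter to amenable groups under additional hypotheses.
They point out in \cite[\S 4]{BKH} that no noncommutative return times theorem is available, even for $\Z$.

We prove such a theorem for all tempered F\o{}lner sequences.
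Both the system that produces the weight and the system on which it is used may be noncommutative.
On the way we show that every bounded weight that is good for all measure-preserving systems is also good for all tracial von Neumann algebras.
The scheme of the proof, namely the construction of almost orthogonal test functions at widely separated scales, is that of \cite{BFKO} and \cite{ZK}.
We build the test functions from stopping projections, so that their products can be estimated by positivity of the trace.

All actions in this article preserve a trace; actions that only preserve a state are not treated.

\subsection*{Summary}
In Section~\ref{sec:background} we fix the notation.

In Section~\ref{sec:pointwise} we extend Lindenstrauss's maximal inequality and pointwise ergodic theorem to semifinite von Neumann algebras (Theorems~\ref{thm:max} and~\ref{thm:pointwise}).

In Section~\ref{sec:weights} we show that the commutative and the noncommutative notions of a universally good weight coincide (Theorem~\ref{thm:transfer}).

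In Section~\ref{sec:rtt} we prove the noncommutative return times theorem (Theorem~\ref{thm:rtt}) and deduce a Wiener--Wintner theorem for arbitrary tempered sequences (Corollary~\ref{cor:ww}).

\section{Background from noncommutative integration}
\label{sec:background}

\subsection{F\o{}lner sequences}
Throughout, $G$ is a locally compact second countable amenable group.
Its left Haar measure is written $|\cdot|$ or $\mathrm{d}g$, and the modular function is normalized by $|Ea|=\Delta(a)|E|$.
The right Haar measure $\rho(E):=|E\inv|$ then satisfies $\Delta(a)\dif\rho(a)=\mathrm{d}a$.
We do not assume that $G$ is unimodular.

We fix a sequence $(\Phi_n)_{n\geq1}$ of compact sets of positive measure that is \emph{F\o{}lner},
\begin{equation}
\label{eq:folner}
\lim_{n\to\infty}\sup_{g\in K}|g\Phi_n\triangle\Phi_n|/|\Phi_n|=0
\quad\text{for every compact }K\subset G,
\end{equation}
and \emph{$C$-tempered},
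\begin{equation}
\label{eq:tempered}
|\tilde\Phi_n|\leq C|\Phi_n|,
\quad\text{where}\quad
\tilde\Phi_n:=\bigcup_{m<n}\Phi_m\inv\Phi_n.
\end{equation}
Every F\o{}lner sequence has a tempered subsequence \cite[Proposition 1.4]{Lin}.
We abbreviate $\ave{g}{n}:=|\Phi_n|\inv\int_{\Phi_n}\mathrm{d}g$.

\subsection{Systems}
We refer to \cite{PX} for noncommutative $L^p$ spaces and measurable operators.
\begin{definition}
A \emph{system} $(\M,\tau)$ is a von Neumann algebra $\M$ with separable predual and a normal semifinite faithful trace $\tau$, together with a $\sigma$-weakly continuous right action $x\mapsto x^g$ of $G$ by trace-preserving $*$-automorphisms.
It is \emph{finite} if $\tau(1)=1$ and \emph{ergodic} if the only invariant elements are the scalars.
\end{definition}
Thus $x^{gh}=(x^g)^h$.
A measure-preserving left action on a standard probability space gives a finite system with $f^g(y)=f(gy)$.
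The action extends to a strongly continuous isometric action on $L^p(\M)$ for $1\leq p<\infty$.
The operator norm is written $\|\cdot\|$.
We will often use that the trace is subadditive on joins of projections, and that a product of two positive elements has nonnegative trace.

A \emph{weight} is a function $c\in L^\infty(G)$, and $\Omega$ denotes the set of real weights bounded by $1$.
The averages to be studied are
\[
A_nx:=\ave{g}{n}x^g
\quad\text{and}\quad
A^c_nx:=\ave{g}{n}c(g)x^g.
\]
If $c\in\Omega$ and $x$ is self-adjoint, then
\begin{equation}
\label{eq:domination}
-A_n|x|\leq A_n^cx\leq A_n|x|.
\end{equation}

\subsection{Almost uniform convergence}
A sequence $z_\bullet=(z_n)$ of measurable operators converges to $z$ \emph{bilaterally almost uniformly} (b.a.u.) if for every $\epsilon>0$ there is a projection $q$ with $\tau(1-q)\leq\epsilon$ and $\|q(z_n-z)q\|\to0$.
It converges \emph{almost uniformly} if one can achieve $\|(z_n-z)q\|\to0$.
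On a probability space both notions reduce to almost everywhere convergence, by Egorov's theorem.

Let $\osc_L(z_\bullet)$ be the infimum of those $\epsilon>0$ for which there is a projection $q$ such that
\[
\tau(1-q)\leq\epsilon
\quad\text{and}\quad
\|q(z_n-z_L)q\|\leq\epsilon\text{ for all }n\geq L.
\]
Intersecting projections, we see that $\osc_L$ is subadditive.
Intersecting countably many of them, we see that $\osc_L(z_\bullet)\to0$ as $L\to\infty$ implies that $z_\bullet$ is Cauchy in the b.a.u.\ sense.
Every such sequence converges b.a.u.\ to a measurable operator \cite[Theorem 2.3]{CLS}.
Hence
\begin{equation}
\label{eq:osc}
z_\bullet\text{ converges b.a.u.}
\iff
\lim_{L\to\infty}\osc_L(z_\bullet)=0.
\end{equation}

\section{Pointwise ergodic theorem}
\label{sec:pointwise}

In the commutative case the two theorems below are due to Lindenstrauss \cite{Lin}.
\begin{theorem}[Maximal inequality]
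\label{thm:max}
Let $(\M,\tau)$ be a system, $x\in L^1(\M)$ a positive element, and $\lambda>0$.
Then there is a projection $q\in\M$ such that
\[
q(A_nx)q\leq\lambda\text{ for all }n
\quad\text{and}\quad
\tau(1-q)\leq48(1+C)\|x\|_1/\lambda.
\]
\end{theorem}
\begin{theorem}[Pointwise ergodic theorem]
\label{thm:pointwise}
Let $(\M,\tau)$ be a system, $1\leq p<\infty$, and $x\in L^p(\M)$.
Then the averages $A_nx$ converge b.a.u.
If $x\in L^2(\M)$, then they converge almost uniformly to the orthogonal projection $Px$ of $x$ onto the invariant vectors.
\end{theorem}
The strong type inequalities follow from Theorem~\ref{thm:max} by the interpolation theorem of Junge and Xu \cite[Theorem 3.1]{JX}: for $1<p<\infty$ and positive $x\in L^p(\M)$ there is $z\in L^p(\M)$ with $A_nx\leq z$ for all $n$ and $\|z\|_p\lesssim_{p,C}\|x\|_p$.
We will not need them.

\subsection{Random coverings by projections}
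Lindenstrauss covers the set on which the maximal function is large by randomly chosen translates $\Phi_nb$, working from large scales to small ones and keeping different scales disjoint.
We attach a projection to each translate.
Translates at different scales are now allowed to overlap, but then their projections must be orthogonal.

We use Poisson processes on $G$ whose intensity $\mu$ is a Radon measure, and count points with multiplicity.
Two standard properties will be needed \cite{LP}.
The expected sum of a nonnegative function $\phi$ over the points is $\int\phi\dif\mu$.
A set $S$ with $\mu(S)=1$ contains exactly one point with probability $1/e$, and conditionally on this event that point has distribution $\mu|_S$.
Expectation with respect to the processes is written $\bE$.

\begin{lemma}[Covering lemma]
\label{lem:covering}
Let $F\colon G\to\M$ be a bounded measurable function with positive values such that $\int\tau(F(h))\dif h<\infty$, and put $F_n(a):=\ave{g}{n}F(ga)$.
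For every $N\in\N$ and $\lambda>0$ there is a random projection-valued function $q$ on $G$ such that
\begin{equation}
\label{eq:covering-bound}
q(a)F_n(a)q(a)\leq\lambda
\quad\text{for all }a\in G\text{ and }n\leq N
\end{equation}
and
\begin{equation}
\label{eq:covering-size}
\bE\int\tau(1-q(a))\dif a\leq\frac{3(1+C)}{\lambda}\int\tau(F(h))\dif h.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi_1,\dots,\Pi_N$ be independent Poisson processes, $\Pi_n$ having intensity $\rho/|\Phi_n|$.
By descending induction on $n=N,\dots,1$ we define projections
\begin{align*}
q_n(a)&:=1-\bigvee\{p_j(b): n<j\leq N,\ b\in\Pi_j,\ a\in\Phi_n\inv\Phi_jb\},\\
p_n(a)&:=1_{(\lambda,\infty)}\big(q_n(a)F_n(a)q_n(a)\big).
\end{align*}
Note that $p_n(a)\leq q_n(a)$, and that the functions $p_n$ and $q_n$ depend only on $\Pi_{n+1},\dots,\Pi_N$.
The joins are finite, because the relevant points $b$ lie in compact sets.
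Since the predual is separable, products, spectral projections, and finite joins are Borel operations on bounded sets with the strong topology.
Thus everything is jointly measurable in $a$ and the processes.

Put
\[
q(a):=\bigwedge_{n\leq N}\big(q_n(a)-p_n(a)\big).
\]
The compression of $F_n(a)$ by $q_n(a)-p_n(a)$ is at most $\lambda$, so \eqref{eq:covering-bound} holds.
We will deduce \eqref{eq:covering-size} from two estimates involving the quantity
\[
S:=\sum_{n\leq N}\bE\int\tau(p_n(a))\dif a.
\]

First, $1-q(a)$ is the join of the projections $p_n(a)$ and of those $p_j(b)$ with $b\in\Pi_j$ for which $a\in\tilde\Phi_jb$.
Subadditivity of the trace and \eqref{eq:tempered} give
\[
\int\tau(1-q(a))\dif a
\leq\sum_n\int\tau(p_n(a))\dif a+\sum_j\sum_{b\in\Pi_j}C|\Phi_j|\Delta(b)\tau(p_j(b)).
\]
The function $p_j$ is independent of $\Pi_j$.
Therefore the sum over $b\in\Pi_j$ has expectation
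\[
C\,\bE\int\tau(p_j(b))\Delta(b)\dif\rho(b)=C\,\bE\int\tau(p_j(b))\dif b,
\]
and we obtain
\begin{equation}
\label{eq:first}
\bE\int\tau(1-q(a))\dif a\leq(1+C)S.
\end{equation}

Second, we have $\lambda\tau(p_n(a))\leq\tau(p_n(a)F_n(a))$ by the definition of $p_n(a)$.
Integrating in $a$ and substituting $h=ga$, we get
\begin{equation}
\label{eq:second}
\lambda S\leq\int\sum_{n\leq N}\bE\,\ave{g}{n}\tau\big(p_n(g\inv h)F(h)\big)\dif h.
\end{equation}
Fix $h\in G$.
If $\Pi_n$ has exactly one point $b$ in $\Phi_n\inv h$, put $r_n:=p_n(b)$, and otherwise put $r_n:=0$.
The projections $r_1,\dots,r_N$ are mutually orthogonal.
Indeed, if $n<j$, $a\in\Phi_n\inv h$, and $b\in\Pi_j\cap\Phi_j\inv h$, then $a\in\Phi_n\inv\Phi_jb$, so that $p_n(a)\leq q_n(a)\leq1-p_j(b)$.
It follows that
\[
\sum_{n\leq N}\tau(r_nF(h))\leq\tau(F(h)).
\]
On the other hand $\rho(\Phi_n\inv h)=|\Phi_n|$.
Thus the intensity of $\Pi_n$, restricted to $\Phi_n\inv h$, is a probability measure, namely the distribution of $g\inv h$ for $g$ uniformly distributed in $\Phi_n$.
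Since $p_n$ is independent of $\Pi_n$, this gives
\[
\bE\,\tau(r_nF(h))=e\inv\,\bE\,\ave{g}{n}\tau\big(p_n(g\inv h)F(h)\big).
\]
Hence the integrand in \eqref{eq:second} is at most $e\,\tau(F(h))$.
Together with \eqref{eq:first} and $e<3$ this proves \eqref{eq:covering-size}.
\end{proof}

\subsection{Transference}
The passage from the group to a system is a Calder\'on transference argument, cf.\ \cite[\S3]{HLW}.
The weak limit in its second half is a standard device that goes back to \cite{Yeadon}.
\begin{proof}[Proof of Theorem~\ref{thm:max}]
Let $N\in\N$, $x_N:=\min(x,N)$, and $K:=\bigcup_{n\leq N}\Phi_n$.
By amenability there is a compact set $E$ of positive measure with $|KE|\leq2|E|$, see \cite{EG}.
Apply Lemma~\ref{lem:covering} to $F(h):=1_{KE}(h)x_N^h$, with $\lambda/4$ in place of $\lambda$.
For $a\in E$ and $n\leq N$ we have $F_n(a)=(A_nx_N)^a$.
By \eqref{eq:covering-size}, for some realization and some $a\in E$ the projection $q_N:=q(a)^{a\inv}$ satisfies
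\[
q_N(A_nx_N)q_N\leq\lambda/4\text{ for }n\leq N
\quad\text{and}\quad
\tau(1-q_N)\leq24(1+C)\|x\|_1/\lambda.
\]

Let $w$ be a $\sigma$-weak limit point of $(q_N)$.
Then $0\leq w\leq1$, and $\tau(1-w)\leq24(1+C)\|x\|_1/\lambda$ by lower semicontinuity of the trace.
If $N\geq\max(n,M)$, then $x_M\leq x_N$ and hence $\|(A_nx_M)^{1/2}q_N\|^2\leq\lambda/4$.
Consequently $\|(A_nx_M)^{1/2}w\|^2\leq\lambda/4$ for all $n$ and $M$.

Put $q:=1_{[1/2,1]}(w)$.
Then $1-q\leq2(1-w)$, which gives the required bound on $\tau(1-q)$.
Moreover $q=wv$ with $\|v\|\leq2$, so that $q(A_nx_M)q\leq\lambda$.
It remains to let $M\to\infty$, recalling that $x_M\to x$ in $L^1(\M)$.
\end{proof}

\subsection{Convergence}
The maximal inequality reduces all convergence questions in this article to $L^2$.
We record this in a form that is uniform in the weight.
\begin{lemma}
\label{lem:reduction}
Let $(\M,\tau)$ be a system and $\mathcal{C}\subset\Omega$.
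Suppose that
\begin{equation}
\label{eq:uniform-osc}
\lim_{L\to\infty}\sup_{c\in\mathcal{C}}\osc_L(A^c_\bullet x)=0
\end{equation}
for every self-adjoint $x\in L^2(\M)$.
Then \eqref{eq:uniform-osc} holds for every $x\in L^p(\M)$, $1\leq p<\infty$.
\end{lemma}
\begin{proof}
We may assume that $x$ is self-adjoint.
Cutting off the large and the small part of the spectrum of $|x|$, we can write $x=x'+x''+x'''$ with self-adjoint summands, where $x'\in L^2(\M)$ and the norms $\|x''\|_1$ and $\|x'''\|$ are as small as we please.
For all $c\in\Omega$ and all $L$ we have $\osc_L(A^c_\bullet x''')\leq2\|x'''\|$.
By \eqref{eq:domination} and Theorem~\ref{thm:max} with $\lambda=\|x''\|_1^{1/2}$, we also have $\osc_L(A^c_\bullet x'')\leq48(1+C)\|x''\|_1^{1/2}$.
The claim follows by subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
By Lemma~\ref{lem:reduction} and \eqref{eq:osc} it suffices to prove the second assertion.
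Let $x\in L^2(\M)$ and $\eta>0$.
The elements $v-v^h$ with $v\in L^2(\M)\cap\M$ and $h\in G$ span a dense subspace of $\ker P$.
Hence $x=Px+y+x'$, where $y$ is a finite sum of such elements and $48(1+C)\|x'\|_2^2\leq\eta^3$.

By \eqref{eq:folner} we have $\|A_ny\|\to0$.
Moreover
\[
A_n(|x'|^2)-|A_nx'|^2=\ave{g}{n}|(x')^g-A_nx'|^2\geq0.
\]
Thus Theorem~\ref{thm:max}, applied to $|x'|^2$ with $\lambda=\eta^2$, provides a projection $q$ such that $\tau(1-q)\leq\eta$ and $\|(A_nx')q\|\leq\eta$ for all $n$.
It follows that $\limsup_n\|(A_nx-Px)q\|\leq\eta$.
Finally, intersect the projections obtained for $\eta=2^{-i}\epsilon$, $i\geq1$.
\end{proof}

\section{Universally good weights}
\label{sec:weights}

A weight $c$ is \emph{universally good} if the averages $\ave{g}{n}c(g)f(gy)$ converge almost everywhere for every measure-preserving action of $G$ on a standard probability space and every bounded measurable function $f$.
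We show that noncommutative systems impose no further condition.
\begin{theorem}
\label{thm:transfer}
Let $c$ be a universally good weight.
Then the averages $A^c_nx$ converge b.a.u.\ for every system $(\M,\tau)$ and every $x\in L^p(\M)$, $1\leq p<\infty$.
\end{theorem}
The converse is obvious.
For $G=\Z$ and $\Phi_n=\{1,\dots,n\}$, the theorem applies for instance to Bourgain's return times weights \cite{BFKO}, to the products of such weights that appear in Rudolph's multiple term return times theorem \cite{Rud}, and to the generalized nilsequences of \cite[Chapter 4]{ZKthesis}.

\subsection{Test functions}
If the weighted averages of $x$ oscillate, then $x$ correlates with an element assembled from translates of projections, with coefficients given by the weight.
The bound on the norm of this element is a duality argument of the kind used by Shulman for tempered sequences in the commutative $L^2$ theory, see \cite[\S5.6]{Tem}.
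\begin{lemma}
\label{lem:test}
Let $x\in L^2(\M)$ be self-adjoint, $c\in\Omega$, and $\osc_L(A^c_\bullet x)>\epsilon>0$.
Then there are $R>L$ and self-adjoint elements $s_L,\dots,s_R\in\M$ with the following properties.
\begin{enumerate}
\item Each $p_n:=|s_n|$ is a projection, $p_{L+1},\dots,p_R$ are mutually orthogonal, and $\sum_{n=L}^Rs_n=0$.
\item The number $t:=\sum_{n=L}^R\tau(p_n)$ satisfies $0<t\leq t_*:=4(1+4C)\|x\|_2^2/\epsilon^2$.
\item The self-adjoint element
\[
u:=\sum_{n=L}^R\ave{g}{n}c(g)s_n^{g\inv}
\]
satisfies $\tau(xu)\geq\epsilon^2$ and $\|u\|_2^2\leq(1+4C)t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $d_n:=A^c_nx-A^c_Lx$.
We run through the list $d_{L+1},-d_{L+1},d_{L+2},-d_{L+2},\dots$, and at the entry $\pm d_n$ we define
\[
p_n^\pm:=1_{(\epsilon,\infty)}(\pm q'd_nq'),
\]
where $q'$ is the complement of the sum of the projections defined before.
This is Cuculescu's construction \cite{Cuc}.
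The projections $p_n^\pm$ are mutually orthogonal, have finite trace, and satisfy $\pm\tau(p_n^\pm d_n)\geq\epsilon\tau(p_n^\pm)$.
The complement $q$ of the sum of all of them satisfies $\|qd_nq\|\leq\epsilon$ for all $n>L$.
By the hypothesis we must have $\tau(1-q)>\epsilon$.
Hence there is $R$ such that $\sum_{n=L+1}^R\tau(p_n^++p_n^-)>\epsilon$.

Put $s_n:=p_n^+-p_n^-$ for $L<n\leq R$ and $s_L:=-\sum_{n=L+1}^Rs_n$.
Then (1) holds, and $p_L=\sum_{n=L+1}^Rp_n$.
In particular $\sum_{n=L}^Rp_n\leq2$ and $t=2\tau(p_L)>2\epsilon$.
By invariance of the trace,
\begin{equation}
\label{eq:correlation}
\tau(xu)=\sum_{n=L}^R\tau(s_nA^c_nx)=\sum_{n=L+1}^R\tau(s_nd_n)\geq\epsilon t/2\geq\epsilon^2.
\end{equation}

Splitting each $s_n$ into its positive and negative parts, we see that $|\tau(s_m^as_n)|\leq\tau(p_m^ap_n)$ for all $a\in G$.
Therefore
\[
\|u\|_2^2\leq\sum_{m,n=L}^R\ave{g}{m}\ave{h}{n}\tau\big(p_m^{g\inv h}p_n\big).
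\]
The terms with $m=n$ contribute at most $t$.
If $m<n$ and $g\in\Phi_m$, then $g\inv\Phi_n\subset\tilde\Phi_n$.
Hence, for fixed $n$, the terms with $m<n$ contribute at most
\[
\frac1{|\Phi_n|}\int_{\tilde\Phi_n}\tau\Big(\big(\sum_{m<n}p_m\big)^ap_n\Big)\dif a\leq2C\tau(p_n).
\]
The terms with $m>n$ are symmetric to these, so $\|u\|_2^2\leq(1+4C)t$.
Combining this with \eqref{eq:correlation} and the Cauchy--Schwarz inequality, we get $\epsilon^2t^2/4\leq(1+4C)\|x\|_2^2\,t$, which is (2).
\end{proof}

\subsection{Self-correlations of weights}
With the weak$^*$ topology, $\Omega$ is a compact metrizable space, and $G$ acts on it continuously on the left by $(a\xi)(g):=\xi(ga)$.
For $c,\xi\in\Omega$ write
\[
\langle c,\xi\rangle_m:=\ave{g}{m}c(g)\xi(g),
\qquad
O^c_{L,R}(\xi):=\max_{L\leq m\leq R}\big|\langle c,\xi\rangle_m-\langle c,\xi\rangle_L\big|.
\]
These are continuous functions of $\xi$.
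The size of $O^c_{L,R}$ on the translates of $c$ plays the role of the orthogonality condition in \cite[\S5.1]{ZKthesis}.
We measure oscillation instead of size, which spares us a separate treatment of the Kronecker factor.

A probability measure on $G$ is called \emph{$L$-admissible} if it is a finite convex combination of the normalized Haar measures on the sets $\Phi_n$, $n\geq L$.
The next proposition converts oscillation in an arbitrary system into oscillation of scalar correlations.
\begin{proposition}
\label{prop:criterion}
Let $(\M,\tau)$ be a system and $x\in L^2(\M)$ be self-adjoint.
Suppose that $\epsilon>0$, $c_k\in\Omega$, and $L_k\to\infty$ are such that $\osc_{L_k}(A^{c_k}_\bullet x)>\epsilon$ for all $k$.
Then, after passing to a subsequence, there are $R_k>L_k$ and $L_k$-admissible measures $\kappa_k$ such that the measures
\[
\nu_k:=\int\delta_{ac_k}\dif\kappa_k(a)
\]
converge weakly to a $G$-invariant probability measure $\nu$ on $\Omega$, and
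\begin{equation}
\label{eq:criterion}
\liminf_{j\to\infty}\int O^{c_j}_{L_j,R_j}\dif\nu>0.
\end{equation}
\end{proposition}
\begin{proof}
For each $k$, let $R_k$, $s_{k,n}$, $p_{k,n}$, $t_k$, and $u_k$ be given by Lemma~\ref{lem:test}.
Let $\kappa_k$ be the convex combination in which $\Phi_n$ has the coefficient $\tau(p_{k,n})/t_k$, for $L_k\leq n\leq R_k$.
The sequence $(u_k)$ is bounded in $L^2(\M)$.
Passing to a subsequence, we may assume that $u_k\to u$ weakly in $L^2(\M)$ and that $\nu_k\to\nu$.
We have $u\neq0$ because $\tau(xu)\geq\epsilon^2$, and $\nu$ is invariant by \eqref{eq:folner}.

Fix $j$ and abbreviate $O_j:=O^{c_j}_{L_j,R_j}$.
With $m$ running through $[L_j,R_j]$ and $n$ through $[L_k,R_k]$, we have
\[
\tau(u_ju_k)=\sum_{m,n}\ave{g}{m}\ave{h}{n}c_j(g)c_k(h)\,\tau\big(s_{j,m}^{g\inv h}s_{k,n}\big).
\]
The trace on the right is bounded in absolute value by $\tau(p_{k,n})$.
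Thus replacing the average over $h\in\Phi_n$ by the average over $h\in g\Phi_n$ changes the whole sum by at most
\[
(R_j-L_j+1)\,t_*\sup_{n\geq L_k}\ \max_{m\leq R_j}\ \sup_{g\in\Phi_m}|g\Phi_n\triangle\Phi_n|/|\Phi_n|.
\]
This tends to $0$ as $k\to\infty$.
Writing $h=ga$, we obtain
\[
\tau(u_ju_k)=\sum_n\ave{a}{n}\tau\Big(\big(\sum_m\langle c_j,ac_k\rangle_m\,s_{j,m}\big)^a s_{k,n}\Big)+o(1).
\]
By part (1) of Lemma~\ref{lem:test}, the inner sum equals
\[
\sum_{m>L_j}\big(\langle c_j,ac_k\rangle_m-\langle c_j,ac_k\rangle_{L_j}\big)s_{j,m}.
\]
Its summands have mutually orthogonal supports, so its operator norm is at most $O_j(ac_k)$.
It follows that
\[
|\tau(u_ju_k)|\leq\sum_n\tau(p_{k,n})\,\ave{a}{n}O_j(ac_k)+o(1)\leq t_*\int O_j\dif\nu_k+o(1).
\]
Letting $k\to\infty$, we get $|\tau(u_ju)|\leq t_*\int O_j\dif\nu$.
As $j\to\infty$ the left-hand side tends to $\|u\|_2^2>0$, and \eqref{eq:criterion} follows.
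\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
The real and imaginary parts of $c$ are universally good, so we may assume that $c\in\Omega$.
Suppose that the conclusion fails.
By \eqref{eq:osc} and Lemma~\ref{lem:reduction}, the hypothesis of Proposition~\ref{prop:criterion} then holds for some $x$, $\epsilon$, and $L_k$, with $c_k=c$ for all $k$.
Let $\nu$ be the resulting invariant measure.

We claim that there is $f\in L^\infty(\Omega,\nu)$ such that, for every $\psi\in L^1(G)$,
\begin{equation}
\label{eq:coordinate}
\int\psi(g)f(g\xi)\dif g=\int\psi(g)\xi(g)\dif g
\quad\text{for }\nu\text{-a.e.\ }\xi.
\end{equation}
If $G$ is discrete, one can take $f(\xi)=\xi(1_G)$.
In general, let $(\phi_i)$ be an approximate identity in $L^1(G)$ that consists of probability densities, and put $f_i(\xi):=\int\phi_i\xi$.
Then $\int\psi(g)f_i(g\xi)\dif g=\int(\phi_i*\psi)\xi$, which tends to $\int\psi\xi$ uniformly in $\xi$.
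The left-hand side of \eqref{eq:coordinate} is a weak$^*$ continuous function of $f\in L^\infty(\nu)$, so any weak$^*$ limit point of $(f_i)$ will do.

By \eqref{eq:coordinate} we have $\langle c,\xi\rangle_m=\ave{g}{m}c(g)f(g\xi)$ almost everywhere.
This converges almost everywhere as $m\to\infty$, since $c$ is universally good.
By dominated convergence $\int O^c_{L_j,R_j}\dif\nu\to0$, contradicting \eqref{eq:criterion}.
\end{proof}

\section{Return times theorem}
\label{sec:rtt}

We now let the weight itself come from a noncommutative system $(\cN,\sigma)$.
Points are replaced by states of $\cN$, not necessarily normal, and a set of almost full measure by the states supported on a projection of almost full trace.

For $b\in\cN$ and $\psi\in L^1(G)$ put $b_\psi:=\int\psi(g)b^g\dif g$.
Every state $\omega$ of $\cN$ determines a weight $c_\omega$, bounded by $\|b\|$, through the formula
\begin{equation}
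\label{eq:c-omega}
\int\psi(g)c_\omega(g)\dif g=\omega(b_\psi),
\quad\psi\in L^1(G).
\end{equation}
If $G$ is discrete or $\omega$ is normal, then simply $c_\omega(g)=\omega(b^g)$.

\begin{theorem}[Return times theorem]
\label{thm:rtt}
Let $(\cN,\sigma)$ be a finite ergodic system, $b\in\cN$, and $\delta>0$.
Then there is a projection $r\in\cN$ with $\sigma(1-r)\leq\delta$ that has the following property.
For every system $(\M,\tau)$, every $x\in L^p(\M)$ with $1\leq p<\infty$, and every state $\omega$ of $\cN$ with $\omega(r)=1$, the averages
\[
\ave{g}{n}c_\omega(g)x^g
\]
converge b.a.u.
More precisely,
\begin{equation}
\label{eq:rtt-uniform}
\lim_{L\to\infty}\ \sup_{\omega(r)=1}\osc_L(A^{c_\omega}_\bullet x)=0.
\end{equation}
\end{theorem}
The point is that $r$ does not depend on $\M$ or $x$.

Suppose that $\cN=L^\infty(Y)$, so that $r$ is a subset of $Y$.
For almost every $y\in r$, evaluation at $y$ defines a character of the separable $C^*$-algebra generated by $r$ and the elements $b_\psi$.
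This character extends to a state $\omega$ with $\omega(r)=1$ and $c_\omega(g)=b(gy)$.
Hence Theorem~\ref{thm:rtt} contains the return times theorems of \cite{BFKO} and \cite{ZK}.

\subsection{Generic states}
We may assume that $b$ is self-adjoint and $\|b\|\leq1$, so that $c_\omega\in\Omega$.
Let $\fA\subset\cN$ be the unital $C^*$-algebra generated by the elements $b_\psi$.
It is separable and invariant, and $a\mapsto y^a$ is norm continuous for each $y\in\fA$.
The element $b_\psi^a$ is of the form $b_{\psi'}$ with $\psi'$ a right translate of $\psi$.
From \eqref{eq:c-omega} we therefore get
\begin{equation}
\label{eq:correlation-state}
\langle c_\omega,ac_{\omega'}\rangle_m=\omega'\big((h^\omega_m)^a\big),
\quad\text{where}\quad
h^\omega_m:=A^{c_\omega}_mb\in\fA,
\end{equation}
for any two states $\omega$ and $\omega'$.

The projection $r$ is found by applying Theorem~\ref{thm:pointwise} to $\cN$ and to its tensor square.
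The second property below replaces the application of Fubini's theorem in the commutative proof.
\begin{lemma}
\label{lem:generic}
There are a projection $r\in\cN$ with $\sigma(1-r)\leq\delta$ and integers $M_1,M_2,\dots$ with the following properties.
\begin{enumerate}
\item For every $y\in\fA$ we have $\|r(A_ny-\sigma(y))r\|\to0$ as $n\to\infty$.
\item Let $\omega$ be a state with $\omega(r)=1$, let $y_1,\dots,y_l\in\cN$ be positive elements with sum $1$, and let $\theta_1,\dots,\theta_l$ be signs.
If $m_1,\dots,m_l,L\geq M_i$, then
\[
\sum_{\alpha=1}^l\theta_\alpha\,\sigma\big(y_\alpha(h^\omega_{m_\alpha}-h^\omega_L)\big)\leq2^{-i}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By ergodicity and Theorem~\ref{thm:pointwise} we have $A_ny\to\sigma(y)$ b.a.u.\ for each $y\in\cN$.
Applying this to a countable dense subset of $\fA$ and intersecting the projections, we find $r_0$ with $\sigma(1-r_0)\leq\delta/2$ for which (1) holds.
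It then holds for every smaller projection.

Consider $\cN\bar\otimes\cN$ with the trace $\sigma\otimes\sigma$ and the diagonal action.
By Theorem~\ref{thm:pointwise} the contractions $w_m:=A_m(b\otimes b)$ converge b.a.u.
Given $0<\eta<1$, we can thus find a projection $q$ with $(\sigma\otimes\sigma)(1-q)\leq\eta^2$ such that $w:=w_m-w_L$ satisfies $\|qwq\|\leq\eta$ whenever $m$ and $L$ are sufficiently large.
Since $\|w\|\leq2$, we have
\[
\pm\big(qw(1-q)+(1-q)wq\big)\leq\eta q+4\eta\inv(1-q).
\]
It follows that $\pm w\leq2\eta+6\eta\inv(1-q)$, and the right-hand side has trace at most $8\eta$.
Hence there are positive elements $Z_i$ and integers $M_i$ such that
\[
\pm(w_m-w_L)\leq Z_i\text{ for }m,L\geq M_i
\quad\text{and}\quad
(\sigma\otimes\sigma)(Z_i)\leq4^{-i}\delta/2.
\]
Put $z_i:=(\id\otimes\sigma)(Z_i)$ and $r_i:=1_{[0,2^{-i}]}(z_i)$.
By Chebyshev's inequality $\sigma(1-r_i)\leq2^{-i}\delta/2$, so the projection $r:=\bigwedge_{i\geq0}r_i$ satisfies $\sigma(1-r)\leq\delta$.

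To prove (2), consider the positive normal functionals $\varphi_\alpha:=\sigma(y_\alpha\,\cdot\,)$, whose sum is $\sigma$.
We have $(\id\otimes\varphi_\alpha)(w_m)=\ave{g}{m}\varphi_\alpha(b^g)b^g$, so \eqref{eq:c-omega} gives
\[
\omega\big((\id\otimes\varphi_\alpha)(w_m)\big)=\ave{g}{m}\varphi_\alpha(b^g)c_\omega(g)=\varphi_\alpha(h^\omega_m).
\]
The slice maps $\id\otimes\varphi_\alpha$ are positive.
Therefore the sum in (2) is at most
\[
\sum_\alpha\omega\big((\id\otimes\varphi_\alpha)(Z_i)\big)=\omega(z_i)=\omega(rz_ir)\leq2^{-i}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rtt}]
Let $r$ be given by Lemma~\ref{lem:generic}.
By \eqref{eq:osc} and Lemma~\ref{lem:reduction} it suffices to prove \eqref{eq:rtt-uniform} for self-adjoint $x\in L^2(\M)$.
If this fails, then Proposition~\ref{prop:criterion} applies to weights $c_k=c_{\omega_k}$ with $\omega_k(r)=1$, and we adopt its notation.
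We will show that
\begin{equation}
\label{eq:goal}
\int O^{c_j}_{L_j,R_j}\dif\nu\leq2^{-i}
\quad\text{whenever}\quad L_j\geq M_i,
\end{equation}
which contradicts \eqref{eq:criterion}.

Fix such a $j$.
Let $\alpha=(m,\theta)$ run through the finite set $\{L_j,\dots,R_j\}\times\{\pm1\}$, and put $d_\alpha:=\theta(h^{\omega_j}_m-h^{\omega_j}_{L_j})\in\fA$.
By \eqref{eq:correlation-state},
\[
O^{c_j}_{L_j,R_j}(ac_k)=\max_\alpha\omega_k(d_\alpha^a).
\]
For each $k$, partition $G$ into Borel sets $E_{k,\alpha}$ such that the maximum is attained at $\alpha$ for $a\in E_{k,\alpha}$.
Define positive functionals on $\fA$ by
\[
\varphi_{k,\alpha}(y):=\int_{E_{k,\alpha}}\omega_k(y^a)\dif\kappa_k(a).
\]
Then $\int O^{c_j}_{L_j,R_j}\dif\nu_k=\sum_\alpha\varphi_{k,\alpha}(d_\alpha)$.

Since the action on $\fA$ is norm continuous, $\sum_\alpha\varphi_{k,\alpha}(y)$ is a convex combination of the numbers $\omega_k(r(A_ny)r)$ with $n\geq L_k$.
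By part (1) of Lemma~\ref{lem:generic} it tends to $\sigma(y)$ as $k\to\infty$.
Hence, along a subsequence, the functionals $\varphi_{k,\alpha}$ converge weakly$^*$ to positive functionals $\varphi_\alpha$ on $\fA$ whose sum is $\sigma|_\fA$.
By the Radon--Nikodym theorem for traces \cite[Part I, Chapter 6]{Dix}, there are positive elements $y_\alpha$ in the weak closure of $\fA$ such that $\varphi_\alpha=\sigma(y_\alpha\,\cdot\,)$ on $\fA$ and $\sum_\alpha y_\alpha=1$.
Thus
\[
\int O^{c_j}_{L_j,R_j}\dif\nu=\sum_\alpha\sigma(y_\alpha d_\alpha),
\]
and \eqref{eq:goal} follows from part (2) of Lemma~\ref{lem:generic}.
\end{proof}

\subsection{Wiener--Wintner theorem}
On matrix algebras the uniformity in \eqref{eq:rtt-uniform} turns into norm convergence.
This extends the Wiener--Wintner theorem of \cite{Lit} to all amenable groups and all tempered F\o{}lner sequences.
\begin{corollary}
\label{cor:ww}
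Let $(\cN,\sigma)$ be a finite ergodic system, $b\in L^1(\cN)$, and $\delta>0$.
Then there is a projection $r$ with $\sigma(1-r)\leq\delta$ such that the sequence
\[
r\big(\ave{g}{n}\chi(g)b^g\big)r
\]
converges in operator norm for every matrix coefficient $\chi$ of every finite-dimensional continuous unitary representation of $G$.
\end{corollary}
\begin{proof}
Suppose first that $b\in\cN$, and let $r$ be given by Theorem~\ref{thm:rtt}.
Let $\pi$ be a representation of dimension $d$.
We make the matrices indexed by $\{0,\dots,d\}$, with the usual trace, into a system by $x^g:=(1\oplus\pi(g))\inv x(1\oplus\pi(g))$.
For the matrix unit $x=e_{0i}$ we have $x^g=\sum_j\pi_{ij}(g)e_{0j}$.

Every nonzero projection in this system has trace at least $1$.
Hence \eqref{eq:rtt-uniform} says that the sequences
\[
\ave{g}{n}\pi_{ij}(g)c_\omega(g)=\omega(A_n^{\pi_{ij}}b)
\]
are Cauchy uniformly in the states $\omega$ with $\omega(r)=1$.
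This gives the claim, because $\|ryr\|\leq2\sup_{\omega(r)=1}|\omega(y)|$ for every $y\in\cN$.

In the general case we may assume that $b$ is self-adjoint.
Choose self-adjoint $b_i\in\cN$, $i\geq1$, with $96(1+C)\|b-b_i\|_1\leq4^{-i}\delta$.
By Theorem~\ref{thm:max} and \eqref{eq:domination} there are projections $r_i$ with $\sigma(1-r_i)\leq2^{-i}\delta/2$ such that
\[
\|r_iA^\chi_n(b-b_i)r_i\|\leq2^{1-i}\|\chi\|_\infty
\quad\text{for all }n\text{ and }\chi.
\]
Let $r_i'$ be the projection provided by the first part for $b_i$ and $2^{-i}\delta/2$.
Then $r:=\bigwedge_i(r_i\wedge r_i')$ has the required property.
\end{proof}

\end{document}
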